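# Metric k-vertex-connectivity can be approximated within 1 + o(1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the minimum-cost $k$-vertex-connected spanning subgraph problem with metric costs, the best known approximation ratio for general $k$ is $2+(k-1)/n$. We obtain ratio $1+O((\log k/k)^{1/3})$ in every metric and for every $n>k$. This breaks the factor 2 for all sufficiently large $k$. It also gives an approximation scheme in fixed-dimensional Euclidean space when $k$ is part of the input.

## 1. Introduction

We are given an $n$-point metric $(V,d)$ and an integer $2\le k<n$. The task is to find a simple $k$-vertex-connected ("$k$-connected") graph on $V$ of minimum total edge length, denoted OPT.

**Previous results.** Khuller and Raghavachari [KR] gave ratio $2+2(k-1)/n$, which Kortsarz and Nutov [KN] improved to $2+(k-1)/n$. Ratio $3/2$ is known for $k=2$ [FJ], and ratio 2 for a few other small values; see the survey [N]. To my knowledge, no ratio below 2 was known for any $k\ge3$. For Euclidean instances, Czumaj and Lingas [CL] gave a polynomial-time approximation scheme (PTAS) when both $k$ and the dimension are fixed.

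For arbitrary costs, Belgi and Nutov [BN] recently obtained ratio 23. Ratios tending to 1 were known for unweighted graphs [CT], and for edge connectivity when parallel edges may be bought [KKOZ, HKZ, KS].

**New results.**

**Theorem.** There is a randomized polynomial-time algorithm that always returns a simple $k$-connected graph on $V$, with expected cost at most
$$\Big(1+O\big((\log k/k)^{1/3}\big)\Big)\,\mathrm{OPT}.$$
The implied constant is absolute.

**Corollary.** In every fixed dimension, Euclidean minimum-cost $k$-connectivity has a randomized PTAS with $k$ part of the input.

*Proof.* Fix an accuracy $\eta$. For $k$ below a threshold depending only on $\eta$, use [CL]. Otherwise round distances up to a fine rational grid, which preserves the triangle inequality, and use the theorem. Markov's inequality applies to the nonnegative excess over OPT. ∎

The constants are large, and I claim no improvement for small $k$. I do not know whether ratio $1+O(1/k)$ is attainable.

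**Approach.** The starting point is the idea behind the light fault-tolerant spanners of Le, Solomon and Than [LST]. They charge neighbourhoods with too few points to the minimum spanning tree (MST). They represent the other neighbourhoods by sets of *surrogate* points, over which connections are spread.

In our problem $\mathrm{OPT}\ge k\cdot\mathrm{MST}/2$, so anything charged $o(k)$ times to the MST is asymptotically free. We use this to replace neighbourhoods by indestructible terminals (§2, §4), round a linear program on those terminals (§5–6), and move the connections back onto surrogates (§7–8).

**Cited tools.** We use Menger's theorem and polynomial-time algorithms for weighted simple $b$-matching, submodular minimization, and linear programming with a separation oracle [GLS]. We also use the following two theorems.

* **Hind–Oellermann [HO].** Suppose that deleting fewer than $\lambda$ edges and non-terminal vertices in total never disconnects two terminals. Then any edge between two non-terminals can be either deleted or contracted while preserving this property.
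* **Mader [M].** Call an edge of a $k$-connected graph critical if deleting it destroys $k$-connectivity. Every cycle of critical edges contains a vertex of degree exactly $k$.

**Conventions.** By [KN] we may assume that $k$ exceeds a large constant. Fix a rational $\varepsilon=\Theta((\log k/k)^{1/3})$ and put
$$\Delta=\lceil\varepsilon^{-2}\rceil,\qquad \lambda=k-\Delta,\qquad \kappa=k-2\Delta .$$
A quantity is *negligible* if it is $O(\varepsilon\,\mathrm{OPT})$. Let $H^*$ be an optimal graph and $M$ the MST weight.

If the pairs at distance at most $s$ form $p\ge2$ components, then $H^*$ has at least $kp/2$ edges longer than $s$, and the MST has $p-1$. Integrating over $s$ gives $\mathrm{OPT}\ge kM/2$. Hence $M\Delta\log k$ is negligible.

We write $N(A)$ for the neighbours of $A$ outside $A$, and $N[A]=A\cup N(A)$.

## 2. Terminals and cores

Let $r(v)$ be the distance from $v$ to its $k$-th nearest other point. We use three immediate facts:

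* $|r(u)-r(v)|\le d(u,v)$.
* At most $k$ points, including $v$, are at distance less than $r(v)$ from $v$.
* A vertex $v$ of degree below $k$ can be given a new edge of length at most $r(v)$.

Call $Q\subseteq V$ *spread* if $d(q,q')>\max\{r(q),r(q')\}/10$ for all distinct $q,q'\in Q$. The next lemma is our form of the charging argument in [LST].

**Lemma 1.** If $Q$ is spread, then $\sum_{q\in Q}r(q)\le20M$.

*Proof.* If $|Q|=1$, use $r(q)\le M$. Otherwise $Q$ has a tour of length at most $2M$, and $r(q)$ is at most ten times the length of the tour edge leaving $q$. ∎

Let $B_v\subset B_v^+$ be the $\lambda$ and the $k$ points nearest to $v$, counting $v$ itself. Call $v$ *compact* if $B_v$ lies within distance $\varepsilon r(v)$ of $v$. We choose a set $T$ of *terminals*, and call $B_t$ the *core* of $t\in T$.

1. Take a maximal spread set $T_c$ of compact points. These are the *compact terminals*.
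2. Scan $V$ in nondecreasing order of $r$. Make $v$ a *diffuse terminal* if no core chosen so far has a point within $2r(v)$ of $v$.

The *home* $h(v)$ is $t$ if $v\in B_t$, and a nearest terminal otherwise. Let $W$ be the set of points outside the cores of compact terminals.

**Lemma 2.**

(a) $T$ is spread and the cores are disjoint.

(b) If $u\in B_t$, then $r(t)/2\le r(u)\le2r(t)$.

(c) $d(v,h(v))\le8r(v)$, and so $r(h(v))\le9r(v)$.

(d) If $t\in T$ and $t\ne h(v)$, then $r(t)\le20d(v,t)$, and so $r(v)\le21d(v,t)$.

(e) $\sum_{v\in W}r(v)$ is negligible.

*Proof.* (a) For two compact terminals this is immediate. If a diffuse $t'$ is chosen after $t$, their cores are disjoint by construction. Also $d(t,t')>2r(t')$, so $r(t)<\frac32d(t,t')$.

(b) Only the lower bound for diffuse $t$ needs proof. If $r(u)<r(t)/2$, then $u$ was scanned before $t$. After that scan some core had a point within $2r(u)$ of $u$, and hence within $2r(t)$ of $t$. This contradicts the choice of $t$.

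(c) If $v$ is in a core, use (b). Otherwise some core $B_t$ has a point $u$ within $2r(v)$ of $v$. Then $r(t)\le2r(u)\le6r(v)$, so $d(v,t)\le8r(v)$.

(d) If $t$ is diffuse and $v$ lies in an earlier core, then $d(v,t)>2r(t)$. In every other case, either $h(v)$ is a nearest terminal or $v$ lies in a core of radius at most $d(t,h(v))/2$. So $d(t,h(v))\le2d(v,t)$, and (a) applies.

(e) A non-compact $v$ has at least $\Delta$ edges in $H^*$ longer than $\varepsilon r(v)$. Their total length is at least $r(v)/\varepsilon$, so these points contribute at most $2\varepsilon\,\mathrm{OPT}$.

By maximality, a compact $v\in W$ is within $r(t)/9$ of some $t\in T_c$. For each $t$ there are at most $k-\lambda=\Delta$ such points, so they contribute $O(\Delta M)$ by Lemma 1. ∎

For $t\in T_c$, let $C_t$ be the ball of radius $r(t)/20$ about $t$. It has at most $k$ points and meets no other compact core. An edge from $B_t$ to $V\setminus C_t$ is *far at $t$*. Its length is at least $r(t)/40$.

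## 3. Two augmentation lemmas

In both lemmas, $G$ is a simple graph on $V$ of minimum degree at least $k$.

Form a digraph from both orientations of the edges of $G$, together with some *candidate arcs*. Call it *$R$-good* if every nonempty $A\subseteq V\setminus R$ has $|N^+(A)|\ge k$, where $N^+(A)$ is the set of out-neighbours outside $A$. This can be tested by maximum flow.

**Lemma 3.** In an $R$-good digraph we can, in polynomial time, discard all but at most one candidate arc out of each vertex and remain $R$-good.

*Proof.* Treat the vertices one at a time. Delete all candidate arcs out of $v$, and call a set *deficient* if it now violates the condition.

A deficient set $A$ contains $v$ and has exactly $k-1$ out-neighbours. Indeed, $A\ne\{v\}$ by the degree bound, and $A-v$ still has at least $k$ out-neighbours. By submodularity of $|N^+|$, the union of two deficient sets is deficient.

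If there are deficient sets, let $A$ be the largest. Some deleted arc $vw$ has $w\notin A\cup N^+(A)$. Restoring it repairs every deficient set. ∎

**Lemma 4** (as in [CT]). If $G+F$ is $k$-connected, where $F$ consists of new edges, then any minimal $F'\subseteq F$ with $G+F'$ $k$-connected is a forest.

*Proof.* A cycle in $F'$ would consist of critical edges and have all degrees at least $k+2$, contrary to Mader's theorem. ∎

**The case $T=\{t\}$.** Let $G$ be a cheapest simple graph of minimum degree at least $k$. It is the complement of a maximum-weight simple $b$-matching and costs at most OPT.

Give every vertex candidate arcs to all of $R=B_t^+$, apply Lemma 3, and buy the surviving arcs as edges. Adding a clique on $R$ now gives a $k$-connected graph, because one side of any separation misses $R$. Prune the new clique edges by Lemma 4. By Lemma 2, the total extra cost is $O(kr(t))$ plus a negligible amount.

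If $|W|\ge k/2$, then $kr(t)$ is negligible by Lemma 2(c,e). Otherwise $t$ is compact. Put $q=n-k$. At least $q$ points are at distance at least $r(t)$ from $t$, and each has at least $k/2$ edges of $H^*$ to $B_t$. Thus $\mathrm{OPT}\ge qkr(t)/4$, which suffices if $q\ge1/\varepsilon$.

If $q<1/\varepsilon$, output the complete graph instead. The ends of a non-edge of $H^*$ have at least $k-q$ common neighbours. Averaging the triangle inequality over them bounds the total length of the non-edges by $\frac{2q}{k-q}\mathrm{OPT}$, which is negligible.

From now on $|T|\ge2$.

## 4. A relaxation

We now regard each terminal as a new object located at its point. Let $b(t)=\varepsilon r(t)$ for compact terminals and $b(t)=r(t)$ for diffuse ones, so $B_t$ lies within $b(t)$ of $t$.

| Variable | Indices | Price per unit |
|---|---|---|
| edge $y_{uv}\in[0,1]$ | pairs in $V$ | $d(u,v)$ |
| leg $x_{vt}\in[0,1]$ | $v\in W$, $t\in T-h(v)$ | $d(v,t)+5b(t)$ |
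| link $z_{tt'}\ge0$ | pairs in $T$ | $d(t,t')+5b(t)+5b(t')$ |
| token $\sigma_v\ge0$ | $v\in W$ | $r(v)$ |
| token $\sigma_t\ge0$ | $t\in T_c$ | $2r(t)$ |

Tokens pay for missing degree. Edges inside compact cores are fixed to 1.

A *cut* is a bipartition of $T$ into two nonempty sides, named by either side. For a cut $S$, let $S_v$ be the side not containing $h(v)$, and let $x(v,S_v)=\sum_{t\in S_v}x_{vt}$. As usual, $\delta(\cdot)$ denotes the pairs with exactly one end in a set. Minimize the total price subject to

$$y(\delta(v))+\sum_t x_{vt}+\sigma_v\ge k\qquad(v\in W),\tag{1}$$
$$\sum_{u\in B_t}y(\delta(u))+\sum_vx_{vt}+z(\delta(t))+\sigma_t\ge k\lambda\qquad(t\in T_c),\tag{2}$$
$$f(S):=z(\delta(S))+\sum_{v\in W}\min\{1,x(v,S_v)\}\ge\lambda\qquad(\text{all cuts }S).\tag{3}$$

If we set $x_{v,h(v)}=1$, the term for $v$ in (3) equals $\min\{1,x(v,S),x(v,T\setminus S)\}$, a concave function of $x(v,S)$. So $f$ is symmetric and submodular, and the program is a linear program with a polynomial-time separation oracle. An optimal solution has $z\le k^2$, so all multigraphs below have polynomial size.

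**Lemma 5.** The optimal price is at most $(1+O(\varepsilon))\mathrm{OPT}$.

*Proof.* In $H^*$, contract each compact core to its terminal. Add the diffuse terminals as new vertices, and join each $v\in W$ to $h(v)$.

Deleting fewer than $\lambda$ edges and vertices of $W$ cannot disconnect two terminals: what remains of $H^*$ is connected, and each diffuse terminal keeps a neighbour in it.

Apply the Hind–Oellermann theorem until no edge joins two non-terminals. The contracted edges form a forest $F$ on $W$. For each cut, the number of crossing terminal–terminal edges plus the number of trees of $F$ adjacent to both sides is at least $\lambda$.

Order $W$ by nondecreasing $r$. Turn each edge of $H^*$ between two different compact cores into a unit of link. For $v\in W$ and $t\ne h(v)$, set $x_{vt}=1$ if

1. $t$ is compact and $H^*$ has an edge $vu$ with $u\in B_t$; or
2. $F$ has an edge $vu$ with $u$ earlier than $v$ and $h(u)=t$.

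Give up one such edge for the leg. If it is of the second kind, give $u$ a token. Set $y=1$ on all remaining edges of $H^*$. Constraints (1) and (2) hold.

Consider a tree adjacent to both sides of a cut $S$. If its vertices have homes on both sides, rule 2 gives it a vertex with $x(v,S_v)\ge1$. Otherwise rule 1 does. So (3) holds.

By Lemma 2(a,d), links and legs of the first kind cost at most $1+O(\varepsilon)$ times the edges they replace. A leg of the second kind costs $O(r(u))$ extra. Root the trees and charge this to the child endpoint of $uv$. The total is negligible by Lemma 2(e).

Finally, fill in the compact cores. In $H^*$, each $u\in B_t$ has at least as many far edges as non-neighbours in $C_t$. Each added edge has length at most $2\varepsilon r(t)$, so this cost is negligible too. ∎

We round an optimal solution using a standard uncrossing argument. Two cuts *cross* if all four intersections of their sides, called *corners*, are nonempty.

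**Lemma 6.** Let $\mathcal T\subseteq\mathcal C$ be families of cuts such that any two crossing members of $\mathcal T$ have a pair of opposite corners in $\mathcal C$. Let $\mathcal L$ be a maximal cross-free subfamily of $\mathcal T$. If a symmetric submodular $f'$ equals $\lambda$ on $\mathcal L$ and is at least $\lambda$ on $\mathcal C\setminus\mathcal T$, then $f'\ge\lambda$ on $\mathcal C$.

*Proof.* Otherwise take a violated $S\in\mathcal C$ crossing the fewest members of $\mathcal L$. It lies in $\mathcal T\setminus\mathcal L$, so it crosses some $S'\in\mathcal L$. Opposite corners $Q,Q'\in\mathcal C$ satisfy
$$f'(Q)+f'(Q')\le f'(S)+f'(S')<2\lambda,$$
so one of them is violated. Every member of $\mathcal L$ that crosses this corner also crosses $S$, and $S'$ does not cross it. This contradicts the choice of $S$. ∎

In our applications, $\mathcal C$ consists of the constrained cuts, $\mathcal T$ of the tight ones, and $f'$ is $f$ after a small perturbation of the variables.

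## 5. Rounding the legs

To *retire* a leg $vt$ of value $\alpha$, set it to zero and add $\alpha$ to both $z_{h(v),t}$ and $\sigma_v$. This decreases none of the left sides of (1)–(3), and it raises the price by $O(\alpha r(v))$.

**Step 1.** Retire all legs with $d(v,t)>r(v)/\varepsilon$. The cost is negligible.

**Step 2.** Let $W_j=\{v\in W:2^j\le r(v)<2^{j+1}\}$ and $s_j=\varepsilon2^j$. Among the terminals with a positive leg from $W_j$, choose a maximal set $X_j$ with pairwise distances at least $s_j$.

Consider a leg $vt$ of value $\alpha>0$ with $v\in W_j$ and $t\notin X_j$. Choose $t'\in X_j$ within $s_j$ of $t$. Delete the leg and add $\alpha$ to $z_{tt'}$. Add as much of $\alpha$ as fits to $x_{vt'}$ (nothing if $t'=h(v)$), and add the rest to $\sigma_v$.

Constraints (1) and (2) are preserved. A cut separating $t$ from $t'$ gains $\alpha$ from the link and loses at most $\alpha$. In any other cut the term of $v$ does not decrease.

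Since $T$ is spread, $r(t),r(t')\le10s_j$, and hence $r(v)\le d(v,t)+10s_j$. So the price rises by $O(\alpha s_j)$, which is $O(\varepsilon\alpha\, d(v,t))$ by Lemma 2(d). The total is negligible.

**Step 3.** Treat each nonempty $W_j$ in turn. Let its positive legs vary in $[0,1]$, with all other variables fixed. Impose (3), and fix the sum of these legs at each $v\in W_j$ and at each $t\in X_j$. Move to a cheapest vertex of this polytope.

Round each remaining fractional leg of $W_j$ up to a multiple of $1/k$, and retire it. This costs $O(2^j)$ per leg. The rounding up serves only to keep bit lengths polynomial.

**Lemma 7.** At the vertex, the number $m$ of fractional legs of $W_j$ is at most $6(|X_j|+|W_j|)$.

*Proof.* Let $\mathcal L$ be a maximal cross-free family of tight cuts. Impose the following equations on a perturbation $\xi$ of the fractional legs.

1. Its sum is zero at each $v\in W_j$ and each $t\in X_j$.
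2. For each $S\in\mathcal L$, the sum of $\xi(v,S_v)$ over all $v\in W_j$ with $x(v,S_v)<1$ is zero.
3. For each $S\in\mathcal L$ and $v\in W_j$ with $x(v,S_v)=1$, we have $\xi(v,S_v)=0$.

An equation of type 2 depends only on the bipartition induced on $X_j\cup h(W_j)$. These bipartitions are cross-free, so there are at most $2(|X_j|+|W_j|)$ such equations.

For fixed $v$, the sets $S_v$ with $S\in\mathcal L$ form a laminar family. Two nested sets with $x(v,S_v)=1$ contain the same positive legs. Thus distinct nontrivial equations of type 3 have disjoint supports. Each involves at least two fractional legs, so there are at most $m/2$ of them.

If $m>6(|X_j|+|W_j|)$, there is a nonzero solution $\xi$. Small moves along $\pm\xi$ keep $f=\lambda$ on $\mathcal L$. They are feasible by Lemma 6, which is impossible at a vertex. ∎

It remains to bound $\sum_j2^j|X_j|$. Bounding each scale separately by the MST would lose a factor depending on $n$, as it does for net-trees. The next lemma avoids this loss.

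**Lemma 8.** $\sum_js_j|X_j|=O(M/\varepsilon)$.

*Proof.* Let $Q$ be a maximal spread subset of $V$. Every $v$ is within $r(v)/9$ of $Q$. Put
$$Q_j=\{q\in Q:2^{j-1}\le r(q)<2^{j+2}\},\qquad \rho_j=3\cdot2^j/\varepsilon .$$
By Step 1, the balls of radius $\rho_j$ about $Q_j$ cover $X_j$. By Lemma 1, $\sum_j|Q_j|\rho_j=O(M/\varepsilon)$.

For each MST edge $uv$, attach a segment of length $d(u,v)$ between $u$ and $v$, and extend $d$ by shortest paths. The resulting metric space is connected and is a union of segments of total length $M$. Let $\Phi(s)$ be the infimum of the sum of diameters over finite covers of this space by sets of diameter at most $s$. Then $\Phi$ is nonincreasing and $0\le\Phi\le M$. We claim
$$s_j|X_j|/4\le\Phi(s_j/8)-\Phi(3\rho_j)+4|Q_j|\rho_j.\tag{4}$$

This is immediate if $|X_j|\le1$. Otherwise take a cover by sets of diameter at most $s_j/8$. For $p\in X_j$, the function $d(p,\cdot)$ takes every value in $[0,s_j/4]$. So the sets meeting the ball of radius $s_j/4$ about $p$ have total diameter at least $s_j/4$. No set meets two of these balls.

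Replace all these sets by the balls of radius $3\rho_j/2$ about $Q_j$. The result is a cover by sets of diameter at most $3\rho_j$, which proves (4).

The ratio between $3\rho_j$ and $s_j/8$ is $72/\varepsilon^2$. So the differences of $\Phi$ in (4), summed over $j$, telescope to $O(M\log(1/\varepsilon))$. ∎

Step 3 therefore costs $O(M/\varepsilon^2+\sum_{v\in W}r(v))$, which is negligible. All legs are now integral.

## 6. Rounding the links and edges

Give each $v\in W$ the hyperedge $\{h(v)\}\cup\{t:x_{vt}=1\}$. Then $f(S)$ is $z(\delta(S))$ plus the number of hyperedges crossing $S$. The next lemma adapts the contraction method of [HKZ] and the counting argument of Jain [J] to this setting.

**Lemma 9.** In polynomial time we can make $z$ integral without raising its price, so that $f\ge\lambda-18$ on all cuts and each $z(\delta(t))$ falls by at most 7.

*Proof.* Let $z^0$ be the initial vector. Restrict each variable to lie between the floor and ceiling of its initial value, and fix it as soon as it is integral.

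Maintain a partition of $T$ into *blocks*, initially singletons. Some blocks will be *released*. A cut is *constrained* if its sides are unions of blocks and neither side is a released block. We require $f\ge\lambda$ on constrained cuts, and $z(\delta(t))\ge\lfloor z^0(\delta(t))\rfloor$ for each unreleased block $\{t\}$. To separate, check single blocks directly, and otherwise minimize $f$ with two blocks prescribed on each side.

While fractional links remain, move to a cheapest vertex and apply one of these rules.

* **Release** an unreleased block incident with at most 3 fractional links.
* **Merge** a side $S$ of a tight constrained cut, if $S$ has at least two blocks and at most 6 fractional links have an end in $S$. It becomes one unreleased block, and the links inside it are rounded down.

Both rules preserve feasibility, and they can be applied only $O(|T|)$ times.

*A rule applies at every fractional vertex.* Suppose not, and let $m>0$ links be fractional. Two crossing tight constrained cuts cannot have two adjacent corners that are released blocks, since their union could be merged. So they have a pair of opposite constrained corners.

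By Lemma 6, the fractional variables are determined by the equations of a cross-free family of tight cuts together with the tight degree constraints. Represent each cut by its side avoiding a fixed block, and each degree constraint by its singleton. Choosing independent equations gives a laminar family of exactly $m$ sets.

Assign each end of a fractional link to the smallest member containing it, if there is one. A minimal member receives at least 4 ends, since no rule applies. A member with one child receives at least 2, because the difference of their equations is nonzero, has coefficients in $\{0,\pm1\}$, and has an integer right side. Members with several children are fewer than minimal members. So more than $2m$ ends are assigned, a contradiction.

*Degrees.* A degree constraint is removed only when it involves at most 6 fractional links. This gives the stated bound.

*Cuts.* From now on $f$ denotes the final function. Every merged set has $f\le\lambda+6$.

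Call a cut *safe* if a side is a union of final blocks, or a union of blocks that took part in one merge. Safe cuts have $f\ge\lambda-6$. Indeed, such a cut is either constrained at the end, or ceased to be constrained when at most 6 fractional links crossed it.

Let $U$ be a cut that is not safe. We find disjoint sets $A_1,A_2$ with $f(A_i)\le\lambda+6$, each split by $U$ into two safe parts. The cut $U$ splits some merged set; let $A_1$ be a minimal one. If there is a second minimal one, take it as $A_2$.

Otherwise the split merged sets form a chain $A_1=S_1\subset\dots\subset S_q$. Since $U$ is not safe, it splits $T\setminus S_1$. Take the largest $i$ such that $U$ splits $T\setminus S_i$, and put $A_2=T\setminus S_i$.

* If $i=q$, both parts of $A_2$ are unions of final blocks.
* If $i<q$, name the sides so that $U\subseteq S_{i+1}$. Then $U\setminus S_i$ and $U\cup S_i$ are unions of blocks merged into $S_{i+1}$, so again both parts are safe.

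Now consider
$$I(A)=f(A\cap U)+f(A\setminus U)-f(A).$$
A hyperedge or unit link contributes to $I(A)$ only if it meets both parts of $A$. It then contributes 2 if it lies inside $A$, and 1 otherwise. As $A_1$ and $A_2$ are disjoint,
$$2f(U)\ge I(A_1)+I(A_2)\ge2(\lambda-18).\qquad∎$$

Next round $y$. Each fractional edge occurs in two of the constraints (1) and (2). Hold the $y$-sum of a constraint fixed while it contains at least three fractional edges. There are fewer such equations than fractional edges, so we can make another edge integral without raising the price. In the end each sum has fallen by at most 2.

Round the tokens up and add nine to each, at negligible cost. We now have an integral solution of price $(1+O(\varepsilon))\mathrm{OPT}$ satisfying (1), (2), and $f\ge\kappa$.

## 7. Replacing terminals by surrogates

### 7.1 Preparation

Split each core $B_t$ into a *reserve* $P_t$ of $\Delta$ points and a set $K_t$ of $\kappa$ *surrogates*. For compact $t$, do this arbitrarily. For diffuse $t$, reserve the points with the fewest legs and retire those legs. By Lemma 2(b,d), this costs an $O(\Delta/\lambda)$ fraction of the price.

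Delete unit links as long as $f\ge\kappa$ is preserved. For each deleted link $tt'$, add to $y$ a missing edge between $B_t$ and $B_{t'}$, if there is one. This does not raise the price. Constraint (2) survives even if no edge is missing, since a compact core among the two then has all degrees at least $2\lambda-1\ge k$. Every remaining link crosses a cut with $f=\kappa$.

Spend the tokens of each compact $t$ on new edges at vertices of $B_t$ whose $y$-degree is below $k$, until (2) holds without tokens. Let $Y$ be the simple graph given by $y$.

For each $v$ outside all cores, add a *home leg* from $v$ to $h(v)$, priced like a leg. The total price of these is negligible.

For compact $t$, let $m_t$ count the leg and link ends at $t$, and let $\ell_t$ count the edges of $Y$ that are far at $t$. By Lemma 2 and the length of far edges,
$$\sum_{t\in T_c}r(t)(m_t+\ell_t)=O(\mathrm{OPT}).\tag{5}$$

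### 7.2 Moving the ends

Build an auxiliary graph whose vertices are the terminals, the unreserved points, and one subdividing vertex for each unit link. Its edges are the legs (including home legs), the subdivided links, and the edges from each $t$ to $K_t$.

Since $f\ge\kappa$, this graph is *robust*: no set of fewer than $\kappa$ non-terminals separates two terminals. The next lemma is in the spirit of supermodular colouring [S].

**Lemma 10.** In polynomial time, every leg or link end at each terminal $t$ can be moved to a surrogate in $K_t$, preserving robustness. For compact $t$, the numbers of ends on its surrogates can be made positive and equal to within one.

*Proof.* Treat one terminal $t$ at a time. Subdivide each edge to be moved by a temporary vertex adjacent to $t$. This preserves robustness.

Call $A$ *admissible* if it contains a terminal, $t\notin N[A]$, and $N(A)$ contains no terminal. Robustness says exactly that $|N(A)|\ge\kappa$ for all admissible $A$. The following standard inequalities hold vertex by vertex, that is, for the indicator functions of the sets:
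$$|N(A\cap A')|+|N(A\cup A')|\le|N(A)|+|N(A')|,\tag{6}$$
$$|N(A\setminus N[A'])|+|N(A'\setminus N[A])|\le|N(A)|+|N(A')|.\tag{7}$$
Let $A,A'$ be admissible. If $A\cap A'$ contains a terminal, then $A\cap A'$ and $A\cup A'$ are admissible. Otherwise $A\setminus N[A']$ and $A'\setminus N[A]$ are admissible.

*Moving one end.* Delete a temporary vertex, and let $v\ne t$ be its other neighbour. Any admissible set that is now deficient contains $v$ and has exactly $\kappa-1$ neighbours.

Two deficient sets share a terminal. Otherwise the two difference sets in (7), which avoid $v$, would violate that inequality. By (6), their union is deficient.

So if deficient sets exist, there is a largest one, and some surrogate $w\in K_t$ is not its neighbour. The edge $vw$ repairs all deficient sets. If none exists, use any surrogate.

*Balancing.* Let $t$ be compact, and suppose $p\in K_t$ has at least two more ends than $w\in K_t$. Call an admissible $A$ a *fragment* if $|N(A)|=\kappa$ and $p,w\in N(A)$. Moving an end from $p$ to $w$ preserves robustness provided every fragment stays adjacent to $p$.

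For two fragments, the applicable inequality (6) or (7) is an equality at every vertex. Hence $A\cap A'$ or $A\setminus N[A']$ is a fragment. It follows that distinct minimal fragments are disjoint.

Each minimal fragment is joined to $w$, so there are fewer of them than ends at $p$. Mark one edge from $p$ into each, and move an unmarked end to $w$. Repeating this balances the numbers.

Every surrogate has an end, since otherwise the other $\kappa-1$ would separate $t$ from the other terminals. All moves can be found by trial, testing robustness by maximum flow. ∎

Remove the terminals and suppress the subdividing vertices. This gives a multigraph $J$ on $V$, with one edge for each leg and each unit link.

**Lemma 11.**

(a) For distinct $t,t'\in T$, there are $\kappa$ vertex-disjoint paths from $K_t$ to $K_{t'}$ that avoid all reserves. They use only edges of $J$ and pairs inside a single surrogate set.

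(b) For compact $t$, each vertex outside $K_t$ has at most one edge of $J$ to $K_t$.

*Proof.* (a) Apply Menger's theorem to the auxiliary graph, with unit capacities on non-terminals. Shortcut each visit to an intermediate terminal.

(b) Suppose $p$ has two such edges. At most one is a leg, so one is a link $tt'$ with $p\in K_{t'}$. Take a cut with $f=\kappa$ crossed by this link.

Consider the subdividing vertices of the crossing links, together with the points whose hyperedges cross. These $\kappa$ vertices separate $t$ from $t'$, even after the ends have been moved. To see this, place every other point on the side of its home.

In this separator, replace the subdividing vertices of the links among our two edges by $p$. The result still separates. It is smaller, because either two vertices were replaced, or one edge is a leg and $p$ was already present. This contradicts robustness. ∎

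For a surrogate $u$ of a compact terminal, call its set of $J$-neighbours its *bundle*, and let $c_u$ be the size of that set. The bundles of one compact core are nonempty and pairwise disjoint.

### 7.3 Rearranging the compact cores

Keep $J$ fixed, and change $Y$ as follows for each compact $t$.

1. While two degrees in $B_t$ differ by at least two, move an edge end from the higher-degree vertex to the lower one, keeping $Y$ simple. The clique on $B_t$ is untouched.
2. Relabel $B_t$ in $Y$ so that $P_t$ has the smallest degrees, and the degrees on $K_t$ are ordered oppositely to the numbers $c_u$.

By (2), the average $Y$-degree in $B_t$ is at least $k-m_t/\lambda$. So the numbers $\deg_Y(u)+c_u$, for $u\in K_t$, have average at least $k$. They differ by at most one, so all are at least $k$. Reserved vertices have degree at least $k-1-m_t/\lambda$.

Each compact $K_t$ has at most two *classes* according to the value of $c_u$. Independently for every class of every compact core, permute its labels in $Y$ uniformly at random. The degree bounds remain true. This is the only use of randomness.

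These changes preserve $\ell_t$ and the number of non-edges between $B_t$ and $C_t$. By (2) and $|C_t|\le k$, the latter number is at most $\ell_t+m_t$. Moving an end of a far edge, or of one of these non-edges, changes the cost by at most $2\varepsilon r(t)$. Comparing the initial and final graphs, (5) shows that the change in cost is negligible.

Form a simple graph $G$ from $Y+J$ by deleting parallel copies that belong to $J$. Then raise every degree to at least $k$, using edges of length at most $r(v)$ at each deficient $v$.

**Lemma 12.** The expected cost of $G$ is at most $(1+O(\varepsilon))\mathrm{OPT}$.

*Proof.* Deficits already present in the multigraph $Y+J$ are paid for by tokens, except at compact reserves. These cost $O(\sum_{t\in T_c}\Delta(1+m_t/\lambda)r(t))$, which is negligible.

Deleting a parallel copy $uw$ with $w\in K_t$, and repairing both degrees, has net cost at most
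$$r(u)+r(w)-d(u,w)\le2r(w)\le4r(t).$$
The price of a leg or link exceeds the length of its edge in $J$ by at least $4b(t)$ for each terminal end $t$. This pays for the deletion if some terminal end is diffuse.

Otherwise, by Lemma 11(b), the deleted edge is a bundle edge that coincides with an edge of $Y$. Fix a compact $t$ and condition on the permutations in the other cores. Each label in $K_t$ has $O(\Delta+\ell_t/\lambda)$ neighbours in $Y$ outside $K_t$, because degrees were balanced. It receives a uniformly random one of the disjoint bundles of its class.

So the expected number of coincidences at $t$ is $O(\Delta+\ell_t/\lambda)$. Their total cost is negligible by Lemma 1 and (5). ∎

We cannot afford an extra edge at every vertex of a compact core. The next lemma shows that most of them need none.

**Lemma 13.** For each compact $t$, we can label the vertices of $K_t$ *accepted* or *rejected* in polynomial time, so that every nonempty accepted set $A\subseteq K_t$ has $|N_G(A)|\ge k$. The expected number rejected is $O(\Delta\log k)$.

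*Proof.* Condition on the other cores, and view the permutation as assigning bundles to labels. Put $a=2\Delta+1$. In advance, shrink every bundle with more than $a$ vertices to size $a$.

Suppose a label $u$ is in a class whose bundles now have size $c$. Fix a set $Y_u$ of exactly $a-c$ of its $Y$-neighbours outside $K_t$. The degree bound above guarantees that there are enough. Let $\Gamma(u)$ be the union of $Y_u$ and the bundle assigned to $u$, and let $\Gamma(A)=\bigcup_{u\in A}\Gamma(u)$.

Reveal the assignments in a fixed order of labels. Accept a label if doing so preserves
$$|\Gamma(A)|\ge|A|+a-1\quad\text{for every nonempty accepted set }A.\tag{8}$$
This can be tested by submodular minimization. Since $K_t$ is a clique, (8) gives $|N_G(A)|\ge\kappa+a-1=k$.

We claim that at most $2a$ unused bundles would cause the next label $u$ to be rejected. At most $a$ bundles meet $Y_u$. Any other bundle causes rejection only if it and $Y_u$ both lie in $\Gamma(A)$ for some accepted set $A$ that is tight in (8).

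We may take $A$ to be a maximal tight set. By submodularity, intersecting tight sets have a tight union, so the maximal ones are disjoint.

Choose one representative from each used bundle. Suppose $Y_u\subseteq\Gamma(A)$, and let $o(A)$ of the $|A|$ representatives belonging to $A$ lie in $Y_u$. The number of vertices of $\Gamma(A)$ that are neither such representatives nor in $Y_u$ is
$$(a-1)-(a-c-o(A))=c-1+o(A).$$
These vertices can contain at most $o(A)$ disjoint bundles of size $c$. Summing over maximal tight sets gives $\sum_Ao(A)\le|Y_u|\le a$, which proves the claim.

When $i$ bundles of the class remain, the rejection probability is therefore at most $2a/i$. Sum over $i$ and over the two classes. ∎

## 8. Reaching connectivity k

Number the terminals $t_0,t_1,\dots$ along a tour of length at most $2M$, with indices modulo $|T|$. Write $B_i,K_i,P_i$ for the sets belonging to $t_i$, and put $E_i=B_{t_i}^+\setminus B_i$, so $|E_i|=\Delta$. Define two root sets
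$$R_j=K_j\cup P_0\cup P_1\qquad(j=0,1).$$

For each $i$ and each $j\in\{0,1\}$, fix the $\kappa$ paths from $K_i$ to $K_j$ given by Lemma 11(a). Use one-vertex paths if $i=j$. A vertex is *$i$-special* if it lies in $P_i\cup E_i$, or is the first vertex of one of these paths that meets $E_i$. There are at most $4\Delta$ such vertices for each $i$.

Add these candidate arcs to $G$:

* from each $v$ that is not an accepted surrogate of a compact terminal, to all of $B^+_{h(v)}$;
* from each $i$-special vertex, to all of $P_{i-1}\cup P_{i-2}$.

Arcs of the first kind have length $O(r(v))$. Since $T$ is spread, those of the second kind have length $O(d(t_i,t_{i-1})+d(t_{i-1},t_{i-2}))$. By Lemmas 1 and 13, the sum over all vertices of their longest candidate arc has expectation
$$O\Big(\sum_{v\in W}r(v)+M\Delta\log k\Big),\tag{9}$$
which is negligible.

**Lemma 14.** The resulting digraph is $R_j$-good for $j=0,1$.

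*Proof.* Every vertex has arcs to all other vertices of its home core, because compact cores are cliques in $G$. In particular, all the fixed paths are directed paths.

Let $A$ be nonempty and disjoint from $R_j$, and let $t_i$ be the home of one of its vertices. Each fixed path from $K_i$ to $K_j$ starts in $A\cup N^+(A)$ and ends outside $A$. So each contains a vertex of $N^+(A)$, which gives $\kappa$ unreserved out-neighbours.

We are done if $N^+(A)$ also contains two whole reserves. Assume it does not. This has three consequences.

* $A$ meets no reserve. Otherwise take the least $l$ with $A\cap P_l\ne\emptyset$. Then $l\ge2$, and $P_{l-1}\cup P_{l-2}\subseteq N^+(A)$.
* All vertices of $A$ have home $t_i$, since $P_{h(v)}\subseteq N^+(A)$ for every $v\in A$.
* $A$ has no $i$-special vertex, since otherwise $P_i\cup P_{i-1}\subseteq N^+(A)$.

If $A$ consists of accepted surrogates, Lemma 13 applies. Otherwise some vertex of $A$ has arcs to all of $B^+_{t_i}$. So the $2\Delta$ vertices of $P_i\cup E_i$ lie in $N^+(A)$.

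Each of the $\kappa$ paths supplies a further out-neighbour outside $P_i\cup E_i$. This is clear for a path avoiding $E_i$. A path meeting $E_i$ starts at an $i$-special vertex of $K_i$, which lies in $N^+(A)$. Hence $|N^+(A)|\ge2\Delta+\kappa=k$. ∎

**Proof of the theorem.** Apply Lemma 3 separately for $R_0$ and $R_1$, and add both sets of surviving arcs to $G$ as undirected edges. By (9), their expected cost is negligible.

Temporarily add all missing edges inside each of $B_0$, $B_1$ and $P_0\cup P_1$. We claim that the graph is now $k$-connected.

Suppose that deleting fewer than $k$ vertices leaves nonempty sides $A,A'$ with no edge between them. By Lemma 14, each side meets both $R_0$ and $R_1$. No clique meets both sides, so we may assume that $A$ misses $P_0\cup P_1$. Then $A$ meets both $K_0$ and $K_1$. Consequently $A'$ misses $B_0\cup B_1\supseteq R_0$, a contradiction.

Prune the temporary edges to a forest by Lemma 4. We bound its cost in three parts.

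* A compact core was already a clique, so it contains no temporary edges.
* Inside a diffuse core $B_t$, the forest costs at most $2\lambda r(t)\le4\sum_{v\in B_t}r(v)$. This is negligible by Lemma 2(e).
* Inside $P_0\cup P_1$, it costs at most $2\Delta M$, which is negligible.

Together with Lemma 12, this gives a simple $k$-connected graph of expected cost at most $(1+O(\varepsilon))\mathrm{OPT}$. Every step runs in polynomial time, and $\varepsilon=\Theta((\log k/k)^{1/3})$. ∎
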